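\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\newcommand{\bA}{{\bf A}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bz}{{\bf z}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\one}{{\bf 1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\NP}{{\rm NP}}
\newcommand{\RP}{{\rm RP}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\head}{head}

\begin{document}

\title{The Computational Limits of Non-convex Approaches\\ for Sparse Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Non-convex programs have better sparse recovery guarantees than $\ell_1$-minimization, provided that their global optima can be found. The classical NP-hardness results for these programs do not say whether the guarantees can be attained efficiently, because they place no recovery condition on the matrix. This paper proves hardness under the recovery conditions themselves, for all algorithms, assuming only $\NP\ne\RP$. Suppose that the $\ell_1$ null space constant of order $2K$ is at most $\gamma<1$. A non-convex decoder then has error at most $2(1+\gamma)$ times the best $K$-term error, while basis pursuit has the factor $2(1+\gamma)/(1-\gamma)$. We show that the second factor is exactly the best one for polynomial-time decoders that fit the measurements. For the $\ell_p$ penalty with $p<1$, no constant factor is attainable, however small the $\ell_p$ null space constant is. Finally, a $K$-sparse signal cannot be recovered in polynomial time from noiseless measurements even if every $gK$ columns are linearly independent, for any constant $g$. The same argument shows that decoding binary linear codes is NP-hard, under randomized reductions, within any constant fraction of the minimum distance.
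\end{abstract}

\section{Introduction}

The task in sparse recovery is to estimate a sparse or compressible vector $\bx\in\R^N$ from
\begin{align}
\by=\bA\bx,\qquad \bA\in\R^{M\times N}.
\end{align}
Most estimators are based on the $J$-minimization problem
\begin{align}\label{Jmin}
\underset{\bz}{\operatorname{argmin}}\ J(\bz)=\sum_{i=1}^NF(z_i)\quad\textrm{subject to}\quad \bA\bz=\by .
\end{align}
For $F(t)=|t|$ this is basis pursuit (BP), a linear program. Non-convex choices such as $F(t)=|t|^p$ with $p<1$ succeed under weaker conditions on $\bA$ \cite{GN,Chartrand,FL,SY}. The extreme case is $\ell_0$-minimization, which only needs every $2K$ columns to be linearly independent. All these statements concern global optima.

Chen and Gu \cite{CG} asked when a tractable algorithm is guaranteed to reach the sparse solution of (\ref{Jmin}). They gave one for weakly convex penalties of small non-convexity, under the null space property. They also proved that these penalties have the same null space constant as the $\ell_1$ norm, so their theorem covers only matrices on which BP succeeds. For $\ell_p$ penalties the null space property is weaker, but convergence results such as \cite{DDFG} are local. It is known that (\ref{Jmin}) is NP-hard in general \cite{Natarajan,GJY}. Those proofs, however, do not produce matrices that are known to satisfy a recovery condition. This leaves the following question.
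\begin{quote}
\emph{Suppose that the null space of $\bA$ is promised to be good enough for a non-convex program to recover every signal. Can some polynomial-time algorithm deliver the same guarantee, or at least a better one than BP?}
\end{quote}
The answer obtained in this paper is as follows.
\begin{quote}
\emph{No, unless $\NP=\RP$. The error bound of BP in terms of the null space constant is optimal, including its numerical value. The stable recovery guarantee of $\ell_p$-minimization and the exact recovery guarantee of $\ell_0$-minimization cannot be attained in polynomial time.}
\end{quote}

Section~\ref{Sec_Pre} collects the background and discusses earlier work. Section~\ref{Sec_Main} states the results. Section~\ref{Sec_Theo} constructs the hard instances and states the lemmas about them. The proofs are in Section~\ref{Sec_Proof}, and Section~\ref{Sec_Conc} concludes.

\section{Preliminary}\label{Sec_Pre}

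The vector $\bz_S$ agrees with $\bz$ on $S$ and vanishes elsewhere, $\one_S$ is the indicator vector of $S$, and $\mathcal N(\bA)$ is the null space of $\bA$. A vector $\bz$ is \emph{feasible} if $\bA\bz=\by$.

\subsection{Null Space Constant and Recovery Guarantees}

Following \cite{GN}, a \emph{sparseness measure} is an even function $F\not\equiv0$ with $F(0)=0$ such that $F(t)$ is non-decreasing and $F(t)/t$ is non-increasing for $t>0$, and $F\ge0$. Such a function is subadditive. We write $\ell_p$ for the penalty $\|\cdot\|_p^p$, and $\ell_0$ for the number $\|\cdot\|_0$ of nonzero entries. The measure $F$ is \emph{weakly convex} \cite{CG} if $F(t)+ct^2$ is convex on $[0,\infty)$ for some $c$. In that case $\alpha=\lim_{t\downarrow0}F(t)/t$ is finite and $F$ is $\alpha$-Lipschitz.

\begin{definition}
The null space constant $\gamma(J,\bA,K)$ is the least $\gamma$ such that $J(\bv_S)\le\gamma J(\bv_{S^c})$ for all $\bv\in\mathcal N(\bA)$ and all $|S|\le K$.
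\end{definition}

Let $\sigma_K(\bx)_J=\min_{|S|\le K}J(\bx_{S^c})$ be the best $K$-term error, written $\sigma_K(\bx)_1$ when $J=\ell_1$.

\begin{definition}
A decoder maps $(\bA,\by,K)$ to a vector $\hat\bx$. It has $J$-factor $C$ on a class of pairs $(\bA,K)$ if
\begin{align*}
J(\hat\bx-\bx)\le C\,\sigma_K(\bx)_J
\end{align*}
whenever $(\bA,K)$ is in the class and $\by=\bA\bx$. It is consistent if $\hat\bx$ is feasible. It is tractable if, on rational input, it returns a rational vector in time polynomial in the input length.
\end{definition}

A tractable decoder may be randomized, and then it need only succeed with probability $2/3$ for each $\bx$. Nothing is required of its output outside the class. In particular, it does not have to verify the promise.

\begin{proposition}\label{prop_nsp}
(From \cite{GN,CDD,FR,CG}).
\begin{enumerate}
\item If $\gamma(J,\bA,K)\le\gamma<1$, then $J$-minimization has $J$-factor $2\frac{1+\gamma}{1-\gamma}$.
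\item If $\gamma(\ell_1,\bA,2K)\le\gamma$, then minimizing the non-convex penalty $\sigma_K(\cdot)_1$ over the feasible vectors has $\ell_1$-factor $2(1+\gamma)$.
\item $\gamma(J,\bA,K)\le\gamma(\ell_1,\bA,K)$, with equality if $F$ is weakly convex.
\end{enumerate}
\end{proposition}

We recall the reason for the first two parts. Let $\bv=\hat\bx-\bx$ and let $T$ attain $\sigma_K(\bx)_J$. In 1), subadditivity gives $J(\bv_{T^c})\le J(\bv_T)+2\sigma_K(\bx)_J$. In 2), one has $\sigma_{2K}(\bv)_1\le2\sigma_K(\bx)_1$. The null space inequality then gives both bounds.

\subsection{Isolation and Probabilistically Checkable Proofs}

\begin{proposition}\label{prop_iso}
(Isolation).
\begin{enumerate}
\item \cite{VV} Suppose that a randomized polynomial-time algorithm rejects every unsatisfiable Boolean formula, and accepts every formula having exactly one satisfying assignment with probability at least a positive constant. Then $\NP=\RP$.
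\item \cite{MVV} Give $n$ elements independent uniform weights from $\{1,\dots,2n\}$. Any fixed nonempty family of subsets has a unique member of minimum weight with probability at least $1/2$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop_pcp}
(Smooth and strong canonical PCPs, Paradise \cite{Paradise}). For every NP relation there are constants $q\ge1$ and $\kappa_0>0$ and a non-adaptive polynomial-time verifier with the following properties. It uses logarithmically many random bits and reads at most $q$ bits of a proof of polynomial length. Every location is read with the same probability. Each witness has one canonical proof, which is always accepted. Any proof is rejected with probability at least $\kappa_0$ times its relative Hamming distance from the set of canonical proofs, where the distance from the empty set is $1$.
\end{proposition}

\subsection{Related Work}

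Minimizing the $\ell_0$, $\ell_p$ or other concave penalties is NP-hard for unrestricted matrices \cite{Natarajan,GJY,CGWWYY}. Computing the null space constant is also NP-hard \cite{TP}, but that concerns checking the promise and not using it. Computational gaps are known for sparse regression with poorly conditioned designs \cite{ZWJ,GVV}. We are not aware of an earlier NP-hardness result for recovery under a null space property. For particular random ensembles, non-convex iterations can do better than BP; see \cite{MRO} for a recent analysis. Such results use more about $\bA$ than its null space constant.

Over a finite field, $\ell_0$-minimization under the uniqueness condition is the problem of decoding a linear code up to half its minimum distance $d$. Vardy \cite{Vardy} raised the question of its NP-hardness. Dumer, Micciancio and Sudan \cite{DMS} proved hardness at radius $(1/2+\epsilon)d$. Their method requires many codewords within the decoding radius, so it stops at $d/2$. We know of no later proof at or below this radius.

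Several ingredients of our reductions come from earlier work. Separating rank-one tensors from all others by their weight is due to Austrin and Khot \cite{AK}. Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR} simplified this idea and carried it to the reals with the kernel of a random integer matrix. Lemma~\ref{lem_base} below is a variant of their constructions with a unique solution. Strong PCPs were used for a clustering problem with a promised unique solution in \cite{FKS}. The linear spaces in Section~\ref{Sec_Theo} are Sherali--Adams lifts \cite{SA} without the sign constraints, and the telescoping in Lemma~\ref{lem_master} resembles the conditioning argument of \cite{BRS}. The new step is the use of \emph{symmetric} tensor powers to amplify uniqueness.

\section{Main Contribution}\label{Sec_Main}

There are three contributions. The first is the exact error bound that tractable decoders can attain under the $\ell_1$ null space property. The second is the classification of non-convex penalties. The third is the hardness of exact recovery under the uniqueness condition. The parameters $\gamma$, $g$, $p$ and $C$ below are fixed constants.

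\subsection{The Optimal Error Bound of Tractable Decoders}

\begin{theorem}\label{thm_l1}
Let $0<\gamma<1$, let $g\ge2$ be an integer, and consider the class of pairs with $\gamma(\ell_1,\bA,gK)\le\gamma$. Put $C_\gamma=\frac{1+\gamma}{1-\gamma}$.
\begin{enumerate}
\item BP is consistent and has $\ell_1$-factor $2C_\gamma$. Unless $\NP=\RP$, no tractable consistent decoder has a smaller $\ell_1$-factor.
\item Keeping the $(g-1)K$ largest entries of the BP solution gives $\ell_1$-factor $\frac g{g-1}C_\gamma$. Unless $\NP=\RP$, no tractable decoder has an $\ell_1$-factor smaller than $C_\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{pf_l1}.
\end{proof}

By Proposition~\ref{prop_nsp}.2), a consistent non-convex decoder has factor $2(1+\gamma)<4$ on the same class. The term $1/(1-\gamma)$ in the familiar bound for BP is therefore the cost of polynomial running time, and no other efficient method can remove it. For example, at $\gamma=0.99$ the non-convex decoder has factor $3.98$, while the best tractable consistent decoder has factor $398$. Letting $\gamma$ tend to $1$ shows that there is a sharp threshold: a constant factor is attainable in polynomial time under the promise $\gamma(\ell_1,\bA,2K)\le\gamma$ if and only if $\gamma<1$.

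\subsection{Performance of Non-convex Penalties in Polynomial Time}

For $\ell_p$ penalties the situation is worse, since no value of the null space constant is small enough.

\begin{theorem}\label{thm_lp}
Let $p\in(0,1)$ be rational, and let $\gamma>0$, $C>0$ and the integer $g\ge1$ be arbitrary. Unless $\NP=\RP$, no tractable decoder has $\ell_p$-factor $C$ on the class of pairs with $\gamma(\ell_p,\bA,gK)\le\gamma$.
\end{theorem}

\begin{proof}
See Section~\ref{pf_lp}.
\end{proof}

On this class the factor of $\ell_p$-minimization itself tends to $2$ as $\gamma\to0$. Hence no initialization, reweighting rule or continuation schedule turns a local method into a polynomial-time method with the guarantee of the global optimum.

The next theorem covers all sparseness measures. Call $F$ \emph{nearly linear} if
\begin{align*}
\sup_{t>0}\frac{F(st)}{sF(t)}=1\qquad\textrm{for every }s>1 .
\end{align*}
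Weakly convex measures are nearly linear, and $|t|^p$ with $p<1$ is not.

\begin{theorem}\label{thm_dich}
Let $F$ be a sparseness measure and let $0<\gamma<1$.
\begin{enumerate}
\item If $F$ is nearly linear, then $\gamma(J,\bA,K)=\gamma(\ell_1,\bA,K)$ for all $(\bA,K)$. Thus BP has $\ell_1$-factor $2C_\gamma$ whenever $\gamma(J,\bA,2K)\le\gamma$.
\item Otherwise, unless $\NP=\RP$, no tractable decoder has a constant $\ell_1$-factor on the class of pairs with $\gamma(J,\bA,2K)\le\gamma$. This remains true under the extra promise $\gamma(\ell_1,\bA,2K)<1$, which ensures that a decoder with $\ell_1$-factor $4$ exists.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{pf_dich}.
\end{proof}

So the equality of null space constants found in \cite{CG} is no accident of weak convexity. It holds for every penalty whose null space property implies tractable stable recovery.

Weakly convex penalties can still be far more accurate than BP on compressible signals. The following theorem shows that this gain is also intractable.

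\begin{theorem}\label{thm_weak}
Let $F$ be weakly convex with $F(1)<\alpha$, and put $C_F=8\alpha/(\alpha-F(1))$. There is an integer $g$ such that the following holds for every $\eta\in(0,1/C_F)$. Consider the instances in which $\gamma(J,\bA,gK)<1$ and $\|\bx-\one_T\|_1\le\eta K$ for some set $T$ of size $K$.
\begin{enumerate}
\item Every feasible $\hat\bx$ with $J(\hat\bx)\le J(\bx)$ satisfies $\|\hat\bx-\bx\|_1\le C_F\eta K$.
\item Unless $\NP=\RP$, no tractable decoder guarantees $\|\hat\bx-\bx\|_1\le0.99K$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{pf_weak}.
\end{proof}

For small $\eta$ the global optimum is almost exact, while an efficient decoder can hardly improve on returning zero.

\subsection{Exactly Sparse Signals}

\begin{theorem}\label{thm_l0}
Let $g\ge2$ be an integer, and let the field be $\R$ (with rational input) or $\F_2$. Unless $\NP=\RP$, no randomized polynomial-time algorithm recovers every $K$-sparse $\bx\in\{0,1\}^N$ from $(\bA,\bA\bx,K)$, even under the promise that every set of at most $gK$ columns of $\bA$ is linearly independent.
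\end{theorem}

\begin{proof}
See Section~\ref{pf_l0}.
\end{proof}

Over $\R$ the promise gives $\gamma(\ell_0,\bA,K)\le1/(g-1)$. Chen and Gu \cite[Theorem 1]{CG} proved that if $\gamma(\ell_0,\bA,K)<1$, the minimizers of bounded weakly convex penalties tend to the signal as the non-convexity grows. They also proposed solving a sequence of problems with different non-convexities. Theorem~\ref{thm_l0} shows that no such scheme can attain that guarantee in polynomial time.

Over $\F_2$, read $\bA$ as a parity-check matrix. The theorem then says that correcting fewer than $d/g$ errors in a binary linear code of minimum distance $d$ is NP-hard under randomized reductions. The case $g=2$ answers the question of \cite{Vardy,DMS} for such reductions.

\subsection{Discussion}

These are worst-case results. They do not apply to a specific ensemble such as Gaussian matrices, or under a restricted isometry constant bounded away from $1$. The signals in Theorems~\ref{thm_l1}--\ref{thm_weak} are compressible. This is unavoidable in Theorems~\ref{thm_l1} and~\ref{thm_weak}, where BP recovers exactly sparse signals. We do not prove that \emph{exact} recovery of sparse signals is hard under the $\ell_p$ null space property for a fixed $p>0$. Theorem~\ref{thm_l0} settles only the case $p=0$.

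\section{Theoretical Analysis}\label{Sec_Theo}

Both reductions use the same operation. For a subspace $V\subseteq\F^\Omega$, let $\Sym^r(V)$ be the space of arrays $X:\Omega^r\to\F$ that are invariant under permuting the $r$ arguments and whose \emph{lines} $X(\omega_1,\dots,\omega_{r-1},\cdot)$ all belong to $V$. It contains $\bu^{\otimes r}$ for every $\bu\in V$. For constant $r$ it is described by polynomially many linear equations.

The role of symmetry is the following. The ordinary tensor power contains $\bv\otimes\bu\otimes\cdots\otimes\bu$, which competes with $\bu^{\otimes r}$ just as closely as $\bv$ competes with $\bu$. A symmetric array must carry the deviation $\bv$ in all $r$ positions, so its cost grows with $r$.

\paragraph{The base space.}
Take a formula with at most one satisfying assignment and apply Proposition~\ref{prop_pcp}. Let $\cE$ be the list of the verifier's tests, one for each random string. Let $\Omega$ be the set of pairs $(e,a)$, where $e\in\cE$ and $a$ is an accepted assignment to the bits read by $e$.

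If the formula is satisfiable, let $\xi$ be its canonical proof and call the pairs $(e,\xi|_e)$ \emph{correct}. All other pairs are \emph{wrong}. If the formula is unsatisfiable, all pairs are wrong. In a proof of length $n$, each bit is read with probability at most $q/n$. Hence, with $\kappa=\kappa_0/q$, in both cases every proof string $\psi$ satisfies
\begin{align}\label{strong}
\#\{e:(e,\psi|_e)\textrm{ is not correct}\}\le\kappa^{-1}\,\#\{e:e\textrm{ rejects }\psi\}.
\end{align}

Let $V\subseteq\R^\Omega$ consist of the vectors $\bu$ for which there are numbers $t(\bu)$ and $t_i(\bu)$ with
\begin{align*}
\sum_a u(e,a)=t(\bu)\ \textrm{ for all }e,\qquad
\sum_{a:\,a_i=1}u(e,a)=t_i(\bu)\ \textrm{ for all $e$ reading bit }i .
\end{align*}
In the satisfiable case, the indicator vector $\chi$ of the correct pairs belongs to $V$ and has $t(\chi)=1$. The first lemma says that a large wrong entry forces some tests to have two large entries.

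\begin{lemma}\label{lem_local}
Let $\bu\in V$ and $\theta>0$. Call a test $e$ split if at least two of the entries $u(e,\cdot)$ exceed $2^{-q-2}\theta$ in magnitude. Then
\begin{align*}
\#\{\omega\textrm{ wrong}:|u(\omega)|>\theta\}\le(2^q+\kappa^{-1})\,\#\{e\textrm{ split}\}.
\end{align*}
\end{lemma}

\begin{proof}
See Section~\ref{pf_local}.
\end{proof}

\paragraph{Marginals.}
Fix a large constant $r$ and put $R=2r$. For $X\in\Sym^R(V)$ define
\begin{align*}
X_R=X,\qquad X_{j-1}(\omega)=t\big(X_j(\omega,\cdot)\big)\quad(\omega\in\Omega^{j-1}).
\end{align*}
Each $X_{j-1}$ is a sum of slices of $X_j$, so $X_j\in\Sym^j(V)$ for all $j$, and $X_0$ is a number. By symmetry, fixing the test in \emph{any} one position of $X_j$ and summing over its assignments gives $X_{j-1}$.

A \emph{block} of $\Omega^j$ is the set of indices with given tests $(e_1,\dots,e_j)$. The entries of $X_j$ in each block sum to $X_0$. An index is correct if all its components are correct, and wrong otherwise. In the satisfiable case each block has exactly one correct index. For $f:\Omega^j\to\R$ write
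\begin{align*}
\langle f\rangle=|\cE|^{-j}\sum_{\omega\in\Omega^j}f(\omega).
\end{align*}
By the triangle inequality, $\langle|X_j|\rangle$ is non-decreasing in $j$.

The next lemma is the main estimate. The weights $1/j$ have a divergent sum, but the constant on the right does not depend on $R$.

\begin{lemma}\label{lem_master}
Let $C_1=2^{q+2}(2^q+\kappa^{-1})$. For all $X\in\Sym^R(V)$ and $\theta>0$,
\begin{align}\label{master}
\sum_{j=1}^R\frac1j\,\big\langle 1\{\textrm{wrong},\ |X_j|>\theta\}\big\rangle\le C_1\big\langle\min\{|X_R|/\theta,1\}\big\rangle .
\end{align}
\end{lemma}

\begin{proof}
See Section~\ref{pf_master}.
\end{proof}

\paragraph{The head.}
Put
\begin{align*}
h=\sum_{j=1}^r\frac1j,\qquad P=r!\,|\cE|^r,\qquad K=hP .
\end{align*}
Let $\head(X)$ be the vector that lists each entry of $X_j$ exactly $P/(j|\cE|^j)$ times, for $1\le j\le r$. Its coordinates inherit the labels correct and wrong. For any function $f$,
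\begin{align}\label{headsum}
\sum_if\big(\head(X)_i\big)=P\sum_{j=1}^r\frac1j\langle f(X_j)\rangle .
\end{align}
In the satisfiable case the correct coordinates form a set $T$ of size $K$, and $\head(\chi^{\otimes R})=\one_T$.

\begin{lemma}\label{lem_mass}
Let $X\in\Sym^R(V)$ and let $S$ be a set of wrong coordinates of the head.
\begin{enumerate}
\item If $|S|\le gK$ for a real $g>0$, then $\displaystyle\|\head(X)_S\|_1\le\frac{g+4C_1}{\sqrt h}\,K\langle|X_R|\rangle$.
\item If $0<p<1$, then $\displaystyle\|\head(X)_S\|_p^p\le\frac{C_1}{(1-p)h}\,K\langle|X_R|^p\rangle$, whatever the size of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section~\ref{pf_mass}.
\end{proof}

Lemma~\ref{lem_mass} is used twice. For unsatisfiable formulas, it shows that even a weak estimate of $T$ is hard to compute.

\begin{lemma}\label{lem_hard}
Let $\zeta\in(0,1)$ and let $r$ be sufficiently large in terms of $\zeta$. Suppose that a randomized polynomial-time algorithm, given a uniquely satisfiable formula, outputs with probability at least $2/3$ a vector $\bz$, indexed by the head, with
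\begin{align*}
\|\bz\|_1\le3K,\qquad\|\bz_T-\one_T\|_1\le(1-\zeta)K .
\end{align*}
Then $\NP=\RP$.
\end{lemma}

\begin{proof}
See Section~\ref{pf_hard}.
\end{proof}

\paragraph{The sensing matrix.}
For satisfiable formulas, Lemma~\ref{lem_mass} gives the null space property once a tail is appended. Fix rational numbers $p\in(0,1]$, $\eta>0$ and $\epsilon\in(0,1/2)$, and an integer $g\ge1$. Let $D=\lceil2gK/\epsilon\rceil$ and choose a rational $\beta>0$ with
\begin{align}\label{beta}
\eta K\le D\beta^p|\cE|^R\le2\eta K .
\end{align}
For $p=1$ we take equality on the left, and for $p<1$ we take a power of two. Let $\iota(X)$ be $\head(X)$ followed by a \emph{tail} that lists each entry of $\beta X_R$ exactly $D$ times. By Gaussian elimination, compute rational $\bA$ and $\by$ such that
\begin{align*}
\{\bz:\bA\bz=\by\}=\{\iota(X):X\in\Sym^R(V),\ X_0=1\}.
\end{align*}
This takes polynomial time. If the right side is empty, the formula is unsatisfiable and is rejected. Otherwise $\mathcal N(\bA)=\{\iota(X):X_0=0\}$.

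In the satisfiable case the signal is $\bx=\iota(\chi^{\otimes R})$. It is feasible, its head is $\one_T$, and
\begin{align}\label{signal}
\sigma_K(\bx)_{\ell_p}\le\|\bx-\one_T\|_p^p=D\beta^p|\cE|^R .
\end{align}

\begin{lemma}\label{lem_nsp}
Let the formula be uniquely satisfiable, and let $r$ be sufficiently large in terms of $p,\eta,\epsilon,g$.
\begin{enumerate}
\item If $p=1$, then
\begin{align}\label{gam1}
\gamma(\ell_1,\bA,gK)\le\frac{1+2\eta\epsilon}{1+2\eta(1-\epsilon)}<1,
\end{align}
and every $\bv\in\mathcal N(\bA)$ satisfies
\begin{align}\label{chain}
2\|\bv_T\|_1\le\|\bv_{\rm head}\|_1\le\|\bv_{\rm tail}\|_1/\eta .
\end{align}
\item If $p<1$, then $\gamma(\ell_p,\bA,gK)\le2\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Section~\ref{pf_nsp}.
\end{proof}

\paragraph{Exactly sparse signals.}
The tail is not available for Theorem~\ref{thm_l0}, so a different base space is needed. Say that a nonzero vector $\bu$ in a subspace $V$ is \emph{isolated with gap} $G$ if $\|\bv\|_0\ge G\|\bu\|_0$ for every $\bv\in V$ that is not a multiple of $\bu$.

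\begin{lemma}\label{lem_base}
There are randomized polynomial-time algorithms that turn
\begin{enumerate}
\item a uniquely satisfiable formula into a subspace over $\F_2$, and
\item a solvable Subset Sum instance into a list of real subspaces defined by rational equations,
\end{enumerate}
with the following property. With probability at least $1/3$, one of the subspaces contains a $0/1$ vector that is isolated with gap $6/5$ and from which a solution of the instance can be computed in polynomial time.
\end{lemma}

\begin{proof}
See Section~\ref{pf_base}.
\end{proof}

\begin{lemma}\label{lem_amp}
Let $0<\delta\le1$. Over any field, if $\bu$ is isolated in $V$ with gap $1+\delta$, then $\bu^{\otimes r}$ is isolated in $\Sym^r(V)$ with gap $\delta^2r/2$.
\end{lemma}

\begin{proof}
See Section~\ref{pf_amp}.
\end{proof}

\section{Proof}\label{Sec_Proof}

Whenever a hypothetical algorithm is run on an input that may violate its promise, it is stopped after its polynomial time bound.

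\subsection{Proof of Lemma~\ref{lem_local}}\label{pf_local}

Each split test contributes at most $2^q$ to the left side. In an unsplit test, the entries other than a largest one have total magnitude at most $\theta/4$. If no unsplit test has an entry of magnitude above $\theta$, we are done.

Otherwise $t=t(\bu)$ satisfies $|t|>3\theta/4$. Define a proof string by setting $\psi_i=1$ exactly when $t_i(\bu)/t>1/2$. Let $e$ be any unsplit test, with a largest entry at $a$. For every bit $i$ read by $e$,
\begin{align*}
|t_i(\bu)-a_it|=\Big|\sum_{b\ne a}(b_i-a_i)u(e,b)\Big|\le\theta/4<|t|/2 .
\end{align*}
Hence $\psi|_e=a$, and so $e$ accepts $\psi$. Moreover, $e$ contributes at most one to the left side, and it does so only if $(e,\psi|_e)$ is wrong. Only split tests can reject $\psi$. By (\ref{strong}), the unsplit tests therefore contribute at most $\kappa^{-1}\#\{e\textrm{ split}\}$. \qed

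\subsection{Proof of Lemma~\ref{lem_master}}\label{pf_master}

Let $f(s)=\min\{2^{q+2}|s|/\theta,1\}$. For $\bu\in V$ and any test $e$,
\begin{align*}
\sum_af(u(e,a))-f(t(\bu))\ge1\{e\textrm{ split}\}.
\end{align*}
Indeed, the left side is non-negative because $f$ is subadditive. For a split test the sum is at least $2$, while $f\le1$.

Apply this inequality and Lemma~\ref{lem_local} to the line $\bu=X_j(\omega,\cdot)$, for which $t(\bu)=X_{j-1}(\omega)$. Summing over $e$ and $\omega\in\Omega^{j-1}$ and dividing by $|\cE|^j$ gives
\begin{align*}
\big\langle1\{\textrm{last component wrong},\ |X_j|>\theta\}\big\rangle\le(2^q+\kappa^{-1})\big(\langle f(X_j)\rangle-\langle f(X_{j-1})\rangle\big).
\end{align*}
A wrong index has at least one wrong component among its $j$ components. Since $X_j$ is symmetric, the left side is at least the $j$th term of (\ref{master}). The right sides telescope over $j$. The lemma follows from $f(X_0)\ge0$ and $f(s)\le2^{q+2}\min\{|s|/\theta,1\}$. \qed

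\subsection{Proof of Lemma~\ref{lem_mass}}\label{pf_mass}

1) Write $a_j=\langle|X_j|\rangle$ and $a=a_R$. We may assume $a>0$. Put $\theta=a/\sqrt h$ and divide the entries on $S$ into three groups by magnitude.

Entries of magnitude at most $\theta$ have total mass at most $gKa/\sqrt h$.

By Lemma~\ref{lem_master}, at most $PC_1a/\theta$ wrong coordinates of the head exceed $\theta$ in magnitude. Those of magnitude at most $2a$ therefore have total mass at most $2PC_1a^2/\theta=2C_1Ka/\sqrt h$.

It remains to bound the entries of magnitude above $2a$. For ${\bf e}\in\cE^j$, let $m_j({\bf e})$ be the $\ell_1$ norm of $X_j$ on the block ${\bf e}$. Then $\mathbb E\,m_j=a_j$ for uniform ${\bf e}$. Summing out either half of the positions shows that
\begin{align*}
m_{2j}({\bf e},{\bf e}')\ge\max\{m_j({\bf e}),m_j({\bf e}')\}\qquad(j\le r).
\end{align*}
Taking ${\bf e},{\bf e}'$ independent and using Jensen's inequality,
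\begin{align*}
a_{2j}-a_j\ge\mathbb E\big(m_j({\bf e})-m_j({\bf e}')\big)_+\ge\mathbb E(m_j-a_j)_+ .
\end{align*}
A block containing an entry above $2a$ has $m_j>2a_j$, and so $m_j\le2(m_j-a_j)$. By (\ref{headsum}), the third group has total mass at most
\begin{align*}
2P\sum_{j=1}^r\frac{a_{2j}-a_j}j\le2P\sum_{l=2}^R(a_l-a_{l-1})\sum_{l/2\le j<l}\frac1j\le2Pa=\frac{2Ka}h .
\end{align*}
Here the inner sum has at most $l/2$ terms, each at most $2/l$. Adding the three bounds proves 1), since $C_1\ge1$ and $h\ge1$.

2) Multiply (\ref{master}) by $p\theta^{p-1}$ and integrate over $\theta>0$. For $s\ge0$,
\begin{align*}
\int_0^\infty1\{s>\theta\}\,p\theta^{p-1}d\theta=s^p,\qquad
\int_0^\infty\min\{s/\theta,1\}\,p\theta^{p-1}d\theta=\frac{s^p}{1-p}.
\end{align*}
Multiplying the resulting inequality by $P=K/h$ proves 2). \qed

\subsection{Proof of Lemma~\ref{lem_hard}}\label{pf_hard}

Take $r$ so large that $(6/\zeta+4C_1)/\sqrt h<\zeta/2$. Given a formula, run the algorithm and put $S=\{i:z_i>\zeta/2\}$. Accept if $|S|\le6K/\zeta$ and the linear program
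\begin{align}\label{LP}
Y\in\Sym^R(V),\qquad Y\ge0,\qquad Y_0=1,\qquad\sum_{i\in S}\head(Y)_i\ge\zeta K/2
\end{align}
is feasible.

Suppose that the formula is uniquely satisfiable and that $\bz$ is as stated. Then $|S|\le6K/\zeta$. Also $(1-\zeta/2)|T\setminus S|\le(1-\zeta)K$, which gives $|T\cap S|\ge\zeta K/2$. So $Y=\chi^{\otimes R}$ solves (\ref{LP}).

Suppose that the formula is unsatisfiable. Then all coordinates are wrong, and every $Y\ge0$ with $Y_0=1$ has $\langle|Y_R|\rangle=1$. If $|S|\le6K/\zeta$, Lemma~\ref{lem_mass}.1) shows that (\ref{LP}) is infeasible. Proposition~\ref{prop_iso}.1) now gives $\NP=\RP$. \qed

\subsection{Proof of Lemma~\ref{lem_nsp}}\label{pf_nsp}

Let $\bv=\iota(X)\ne{\bf 0}$ with $X_0=0$, and let $|S|\le gK$. Denote by $W$ the set of wrong coordinates of the head, and put $\tau=\|\bv_{\rm tail}\|_p^p$. We record three facts.

First, (\ref{beta}) gives $\tau\ge\eta K\langle|X_R|^p\rangle$. Second, every entry of the tail occurs $D$ times, so
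\begin{align}\label{tailS}
\|\bv_{S\cap{\rm tail}}\|_p^p\le|S|\tau/D\le\epsilon\tau/2 .
\end{align}
Third, each block sums to zero and has one correct index, so subadditivity gives
\begin{align}\label{TW}
\|\bv_T\|_p^p\le\|\bv_W\|_p^p .
\end{align}

1) By (\ref{headsum}) and the monotonicity of $\langle|X_j|\rangle$, we have $\|\bv_{\rm head}\|_1\le K\langle|X_R|\rangle=\tau/\eta$. Together with (\ref{TW}) this proves (\ref{chain}).

Take $r$ so large that $(g+4C_1)/\sqrt h\le\epsilon\eta/2$. Lemma~\ref{lem_mass}.1) and (\ref{tailS}) give $\|\bv_{S\setminus T}\|_1\le\epsilon\tau$. Using (\ref{TW}),
\begin{align*}
\frac{\|\bv_S\|_1}{\|\bv_{S^c}\|_1}\le\frac{\|\bv_T\|_1+\epsilon\tau}{\|\bv_W\|_1+\tau-\epsilon\tau}\le\frac{\|\bv_T\|_1+\epsilon\tau}{\|\bv_T\|_1+(1-\epsilon)\tau}.
\end{align*}
The last expression increases with $\|\bv_T\|_1$, which is at most $\tau/(2\eta)$ by (\ref{chain}). This proves (\ref{gam1}).

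2) By (\ref{TW}) and Lemma~\ref{lem_mass}.2),
\begin{align*}
\|\bv_{\rm head}\|_p^p\le\frac{2C_1}{(1-p)h\eta}\,\tau\le\epsilon\tau/2
\end{align*}
for large $r$. With (\ref{tailS}) we get $\|\bv_S\|_p^p\le\epsilon\tau$ and $\|\bv_{S^c}\|_p^p\ge\tau/2$. \qed

\subsection{Proof of Theorem~\ref{thm_l1}}\label{pf_l1}

\emph{Upper bounds.} The bound for BP is Proposition~\ref{prop_nsp}.1). Let $\hat\bx$ be the BP solution, $\bv=\hat\bx-\bx$ and $\sigma=\sigma_K(\bx)_1$. We may assume $gK<N$, since otherwise $\bv={\bf 0}$. Let $T$ index the $K$ largest entries of $\bx$, and let $U$ index the $(g-1)K$ largest entries of $\hat\bx$. Then
\begin{align*}
\|\bv_{T\cup U}\|_1+\sigma\le\frac\gamma{1+\gamma}\cdot2C_\gamma\sigma+\sigma=C_\gamma\sigma .
\end{align*}
Since $|U\setminus T|=(g-2)K+|T\setminus U|\ge(g-1)|T\setminus U|$,
\begin{align*}
\|\hat\bx_{T\setminus U}\|_1\le\frac{\|\hat\bx_{U\setminus T}\|_1}{g-1}\le\frac{\|\bv_{T\cup U}\|_1+\sigma}{g-1}.
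\end{align*}
Therefore $\|\hat\bx_U-\bx\|_1\le\|\bv_{T\cup U}\|_1+\sigma+\|\hat\bx_{T\setminus U}\|_1\le\frac g{g-1}C_\gamma\sigma$.

\emph{Lower bound in 1).} Suppose that a tractable consistent decoder has factor $C$ with $0<C<2C_\gamma$. At $\eta=(1-\gamma)/(2\gamma)$ we have $1/(1+2\eta)=\gamma$ and $(1+\eta)/\eta=C_\gamma$. Choose a slightly larger rational $\eta$ for which
\begin{align*}
\zeta=1-\frac{C\eta}{2(1+\eta)}>0 .
\end{align*}
Then choose $\epsilon$ so that the bound (\ref{gam1}) is at most $\gamma$. Finally take $r$ large enough for Lemmas~\ref{lem_hard} and~\ref{lem_nsp}.

For a uniquely satisfiable formula, the instance with $p=1$ belongs to the class. The error $\bv=\hat\bx-\bx$ lies in $\mathcal N(\bA)$, and $\|\bv\|_1\le C\eta K$ by (\ref{signal}). By (\ref{chain}),
\begin{align*}
2\|\bv_T\|_1\le\|\bv_{\rm head}\|_1\le\frac{\|\bv\|_1}{1+\eta}\le2(1-\zeta)K .
\end{align*}
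So the head of $\hat\bx$ satisfies the hypothesis of Lemma~\ref{lem_hard}, and $\NP=\RP$.

\emph{Lower bound in 2).} Replace the output of a decoder by a nearest feasible vector in the $\ell_1$ norm. This is a linear program, and it at most doubles the error. A factor below $C_\gamma$ would therefore contradict 1). \qed

\subsection{Proof of Theorem~\ref{thm_lp}}\label{pf_lp}

Choose rational $\eta\le1/(8C)$ and $\epsilon<\min\{\gamma,1\}/2$, and take $r$ large. By Lemma~\ref{lem_nsp}.2), the instance built from a uniquely satisfiable formula belongs to the class. By (\ref{beta}) and (\ref{signal}), a decoder with factor $C$ has $\|\hat\bx-\bx\|_p^p\le K/4$.

Round each entry in the head of $\hat\bx$ to the nearer of $0$ and $1$. Every coordinate where the result differs from $\one_T$ contributes at least $2^{-p}\ge1/2$ to the error, so there are at most $K/2$ of them. Lemma~\ref{lem_hard} applies with $\zeta=1/2$. \qed

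\subsection{Proof of Theorem~\ref{thm_dich}}\label{pf_dich}

1) Let $\bv\in\mathcal N(\bA)$ be nonzero, and let $s>1$ bound the ratios between its nonzero magnitudes. For any $\epsilon>0$ there is $t>0$ such that $F(u)/u$ lies between $(1-\epsilon)F(t)/t$ and $F(t)/t$ for all $u\in[t,st]$. Scale $\bv$ so that its nonzero magnitudes lie in $[t,st]$. For $|S|\le K$ we obtain
\begin{align*}
(1-\epsilon)\|\bv_S\|_1\le\gamma(J,\bA,K)\|\bv_{S^c}\|_1 .
\end{align*}
Hence $\gamma(\ell_1,\bA,K)\le\gamma(J,\bA,K)$. The reverse inequality is Proposition~\ref{prop_nsp}.3).

2) There are $s>1$ and $\lambda<1$ with $F(st)/(st)\le\lambda F(t)/t$ for all $t>0$. Since the left side is non-increasing in $s$, we may take $s$ to be an integer. Choose $k$ with $4\lambda^k\le\gamma$ and put $g=2(s^k+1)$. We claim that
\begin{align*}
\gamma(\ell_1,\bA,gK)\le1\quad\Longrightarrow\quad\gamma(J,\bA,2K)\le\gamma .
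\end{align*}
Let $\bv\in\mathcal N(\bA)$ be nonzero, let $|S|\le2K$, and put $u=\|\bv\|_1/(2K)$. From $F(t)\le F(u)(1+|t|/u)$ we get $J(\bv_S)\le4KF(u)$. Now remove $S$ and the $2Ks^k$ largest entries of $\bv$. The remaining entries have magnitude at most $u/s^k$ and total mass at least $Ku$. Hence $J(\bv_{S^c})\ge\lambda^{-k}KF(u)$, which proves the claim.

The class in 2) thus contains the class $\gamma(\ell_1,\bA,gK)\le\gamma'$ for every $\gamma'<1$. Apply Theorem~\ref{thm_l1}.2) and let $\gamma'\to1$. \qed

\subsection{Proof of Theorem~\ref{thm_weak}}\label{pf_weak}

Choose $g\ge2$ such that $F(t)\ge\frac12(\alpha+F(1))|t|$ for $|t|\le1/(g-1)$. By Proposition~\ref{prop_nsp}.3), the promise on $\bA$ means $\gamma(\ell_1,\bA,gK)<1$.

1) Let $\bv=\hat\bx-\bx\ne{\bf 0}$. Let $S$ consist of $T$ and the $(g-1)K$ largest entries of $\bv$ outside $T$, so that $\|\bv_S\|_1\le\|\bv\|_1/2\le\|\bv_{S^c}\|_1$. Put
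\begin{align*}
\mu=\min\{\|\bv\|_1/2,K\},\qquad s=2\mu/\|\bv\|_1\le1 .
\end{align*}
Since $\|s\bv_S\|_1\le K$, the entries of $s\bv$ outside $S$ have magnitude at most $1/(g-1)$. Thus
\begin{align*}
J(\bv_{T^c})\ge J(s\bv_{S^c})\ge\tfrac12(\alpha+F(1))\mu .
\end{align*}
For $i\in T$ we have $F(1+v_i)\ge F(1)(1-\min\{|v_i|,1\})$, and $\sum_{i\in T}\min\{|v_i|,1\}\le\mu$. Adding these bounds,
\begin{align*}
J(\one_T+\bv)-J(\one_T)\ge\tfrac12(\alpha-F(1))\mu .
\end{align*}
Since $F$ is $\alpha$-Lipschitz and $J(\bx+\bv)\le J(\bx)$, the left side is at most $2\alpha\eta K$. So $\mu\le C_F\eta K/2<K$, and therefore $\|\bv\|_1=2\mu\le C_F\eta K$.

2) Decreasing $\eta$ if necessary, assume that it is rational. Use the instance with $p=1$, $\epsilon=1/4$ and large $r$. It satisfies the promises by (\ref{signal}) and (\ref{gam1}). If $\|\hat\bx-\bx\|_1\le0.99K$, then Lemma~\ref{lem_hard} applies to the head of $\hat\bx$ with $\zeta=0.01$. \qed

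\subsection{Proof of Lemma~\ref{lem_base}}\label{pf_base}

Both cases rest on the following observation from \cite{AK,BGLR}. Suppose that in a subspace $\mathcal C$ every nonzero vector has at least $d_1$ nonzero entries, and every two-dimensional subspace is supported on at least $d_2$ coordinates. Then a matrix of rank at least two in $\Sym^2(\mathcal C)$ has at least $d_2$ nonzero rows, and hence at least $d_1d_2$ nonzero entries.

1) Write the formula as a circuit of NAND gates with wires $w_1,\dots,w_n$, and add a variable $w_0$. Over $\F_2$, impose $w_i^2=w_0w_i$ for all $i$. Impose $w_k^2=w_0^2+w_iw_j$ for each gate with inputs $i,j$ and output $k$, and $w_k^2=w_0^2$ for the final output $k$. This system has exactly one nonzero solution ${\bf w}$. Replacing each product $w_iw_j$ by $U_{ij}$ defines a linear space of symmetric matrices $\bf U$. Its only element of rank one is ${\bf w}{\bf w}^{\rm T}$.

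Let $\bf G$ be a uniformly random $L\times(n+1)$ binary matrix, where $L$ is a large constant multiple of $n$. By Hoeffding's inequality and a union bound, with probability at least $1/2$ every ${\bf G}\bv$ with $\bv\ne{\bf 0}$ has weight between $0.48L$ and $0.52L$. Output the space of matrices ${\bf GUG}^{\rm T}$.

The matrix $({\bf Gw})({\bf Gw})^{\rm T}$ has weight at most $(0.52L)^2$, and it determines $\bf w$ by linear algebra. All other nonzero elements have rank at least two. In a two-dimensional binary space, each coordinate of the support is nonzero in exactly two of the three nonzero vectors. So we may take $d_1=0.48L$ and $d_2=1.5d_1$. The gap is at least $1.5(0.48/0.52)^2>6/5$.

2) The instance asks for $b\in\{0,1\}^k$ with $\sum_ic_ib_i=c_0$, where the $c_i$ are integers. By adding zero items, assume that $k$ is even and at least $4$. Put
\begin{align*}
B=k^{20},\qquad Q=B^{11},\qquad m=10k,\qquad n=2kQ\le B^{11.1}.
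\end{align*}
Index $n$ coordinates by triples $(i,b,l)$ with $1\le i\le k$, $b\in\{0,1\}$ and $1\le l\le Q$. Let $\bf H$ be an $m\times n$ matrix with independent entries, uniform on $\{-B,\dots,B\}$.

\emph{The kernel of $\bf H$ has no short vectors.} A subspace of dimension at most $s$ is determined by at most $s$ coordinates. So it contains a random column with probability at most $B^{s-m}$. If $s$ columns have rank at most $s-j$, then $j$ of them lie in the span of the others. The probability that this happens for some $s$ columns is at most $n^ss^jB^{j(s-m)}$. This is at most $kB^{-0.32k}$ for $(j,s)=(1,\lfloor0.8k\rfloor)$, and at most $3k^2B^{-0.35k}$ for $(j,s)=(2,1.5k)$. Hence, with probability at least $0.99$, we may take $d_1=0.8k$ and $d_2=1.5k$ for $\mathcal N({\bf H})$.

\emph{The kernel of $\bf H$ encodes a solution.} Fix a solution $b$. Let $Z$ count the tuples $(l_1,\dots,l_k)$ for which the columns $(i,b_i,l_i)$ sum to zero. Let $\pi$ be the probability that $k$ independent columns sum to zero, so that $\mathbb EZ=Q^k\pi$. By symmetry of the entries, $\pi$ is the collision probability of a sum of $k/2$ columns. Thus $\pi\ge(kB+1)^{-m}$.

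Let $\varphi$ be the characteristic function of one column, viewed on the torus with its uniform probability measure. It is real and $k$ is even, so $\pi=\int|\varphi|^k$. By Fourier inversion and H\"older's inequality, a sum of $k-j$ columns takes any given value with probability at most $\int|\varphi|^{k-j}\le\pi^{1-j/k}$. Grouping pairs of tuples by the number $j$ of their agreements,
\begin{align*}
\mathbb EZ^2\le Q^k\sum_{j=0}^k\binom kjQ^{k-j}\pi^{2-j/k}=(\mathbb EZ)^2\Big(1+\frac{\pi^{-1/k}}Q\Big)^k\le e^{0.01}(\mathbb EZ)^2 .
\end{align*}
The last step uses $Q\ge100k(kB+1)^{10}$. Hence $\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2\ge0.99$.

\emph{Isolation.} Put $t(\bz)=\sum_{b,l}z_{1,b,l}$ and consider the linear equations
\begin{align}\label{linsys}
{\bf H}\bz={\bf 0},\qquad\sum_{b,l}z_{i,b,l}=t(\bz)\ \ (1\le i\le k),\qquad\sum_{i,l}c_iz_{i,1,l}=c_0\,t(\bz).
\end{align}
Every $0/1$ solution with $t(\bz)=1$ has weight $k$ and displays a solution of the Subset Sum instance. If $Z>0$, such vectors exist. Choose ${\bf w}$ uniformly from $\{1,\dots,2n\}^n$. By Proposition~\ref{prop_iso}.2), with probability at least $1/2$ exactly one of these vectors, say $\bz^*$, minimizes ${\bf w}^{\rm T}\bz$.

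For each integer $W$ with $1\le W\le2nk$, let $\mathcal C_W$ be defined by (\ref{linsys}) and ${\bf w}^{\rm T}\bz=W\,t(\bz)$. Output the list of the spaces
\begin{align*}
V_W=\big\{X\in\Sym^2(\mathcal C_W):X(\omega,\omega)=t(X(\omega,\cdot))\textrm{ for all }\omega\big\}.
\end{align*}
Take $W={\bf w}^{\rm T}\bz^*$. Then $V_W$ contains $\bz^*\bz^{*\rm T}$, which has weight $k^2$. Any element of rank one is $\pm\bz\bz^{\rm T}$, where $\bz\in\mathcal C_W$ is nonzero and $z_\omega^2=t(\bz)z_\omega$ for all $\omega$. So $t(\bz)\ne0$ and $\bz/t(\bz)$ is a $0/1$ vector, which must be $\bz^*$. Elements of higher rank have weight at least $d_1d_2=1.2k^2$. All the required events hold together with probability at least $0.49$. \qed

\subsection{Proof of Lemma~\ref{lem_amp}}\label{pf_amp}

Let $T$ be the support of $\bu$ and put $k=|T|$. Every nonzero vector of $V$ has at least $k$ nonzero entries. A vector of $V$ with a nonzero entry outside $T$ has at least $(1+\delta)k$ nonzero entries, and at least $\delta k$ of them lie outside $T$. A vector of $V$ supported in $T$ is a multiple of $\bu$.

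Let $X\in\Sym^r(V)$ not be a multiple of $\bu^{\otimes r}$. Among the indices of its nonzero entries, let $j$ be the largest number of components outside $T$. If $j=0$, then every line is a multiple of $\bu$, so $X(\omega)/\prod_iu(\omega_i)$ is constant on $T^r$. This is excluded, so $j\ge1$.

Fix any set $I$ of $j$ positions. By symmetry there is a nonzero entry whose components outside $T$ are exactly those in $I$. Starting from this entry, re-choose the components one at a time, always moving to a nonzero entry on the current line. Different sequences of choices end at different entries. A position in $I$ offers at least $(1+\delta)k$ choices, and any other position offers at least $k$. Hence
\begin{align}\label{amp1}
\|X\|_0\ge(1+\delta)^jk^r .
\end{align}

Now allow only choices outside $T$ at the positions in $I$. There are at least $\delta k$ of these at each such position. At the other positions all choices lie in $T$, by the maximality of $j$. This yields at least $\delta^jk^r$ nonzero entries whose components outside $T$ are exactly those in $I$. Different sets $I$ give disjoint families of entries, so
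\begin{align}\label{amp2}
\|X\|_0\ge\binom rj\delta^jk^r\ge(\delta r/j)^jk^r .
\end{align}

If $j>\delta r/2$, then (\ref{amp1}) is at least $(\delta^2r/2)k^r$. If $j\le\delta r/2$, then (\ref{amp2}) is at least $(\delta r/j)2^{j-1}k^r\ge\delta rk^r$. \qed

\subsection{Proof of Theorem~\ref{thm_l0}}\label{pf_l0}

Suppose that such an algorithm exists, and put $r=50g+1$. For each subspace $V$ from Lemma~\ref{lem_base} and each index $\omega$, consider the affine space
\begin{align*}
\{X\in\Sym^r(V):X(\omega)=1\}.
\end{align*}
If it is nonempty, write it as $\{\bz:\bA\bz=\by\}$ and run the algorithm for every $K\le N$. This takes polynomial time.

Suppose that $V$ contains the isolated vector $\bu$ of Lemma~\ref{lem_base}. Consider a run in which $\omega$ is in the support of $\bx=\bu^{\otimes r}$ and $K=\|\bx\|_0$. Then $\bA\bx=\by$. The null space of $\bA$ consists of the arrays with $X(\omega)=0$, so it contains no nonzero multiple of $\bx$. By Lemma~\ref{lem_amp} with $\delta=1/5$, its nonzero elements have weight at least $rK/50>gK$.

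The promise therefore holds, and the algorithm returns $\bx$ with probability at least $2/3$. Any nonzero line of $\bx$ equals $\bu$, which yields a solution of the original instance. We accept only after checking that solution. Over $\R$ this puts Subset Sum in RP, and over $\F_2$ Proposition~\ref{prop_iso}.1) applies. In both cases $\NP=\RP$. \qed

\section{Conclusion}\label{Sec_Conc}

This paper studies which guarantees of non-convex sparse recovery survive when the decoder must run in polynomial time. Assuming $\NP\ne\RP$, the error bound of BP under the null space property is optimal. A penalty either has the same null space constant as the $\ell_1$ norm, or its null space property does not suffice for tractable stable recovery. Uniqueness of the sparse solution does not make it computable, even with an arbitrarily large constant margin. A convergence theorem that goes beyond these limits must use further information about the matrix or the signal.

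Two questions remain. The first is whether exact recovery of sparse signals is NP-hard under the $\ell_p$ null space property for a fixed $p\in(0,1)$. Our approach would need a robust version of Lemma~\ref{lem_base}. The second is whether recovery is NP-hard under a restricted isometry constant that is bounded away from $1$. The proof of Lemma~\ref{lem_master} relies on subadditivity and does not extend to the Euclidean norm.

\end{document}
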